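\documentclass[10pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,tikz}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[]{The argument of the zeta function\\ changes sign at the Gaussian rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S(t)=\pi^{-1}\arg\zeta(1/2+it)$. We determine, unconditionally, the order of magnitude of the number of its sign changes:
$$ \#\left\{\mbox{sign changes of $S$ in } [T,2T]\right\} \asymp \frac{T\log T}{\sqrt{\log\log T}}.$$
This is the order conjectured by Selberg. It follows that the $n$-th zero lies in the interval assigned to it by Gram's law for $\asymp N/\sqrt{\log\log N}$ indices $n\le N$. We also prove the central limit theorem for $S$ with error $O(1/\sqrt{\log\log T})$, and obtain the conjectured constant on average over nearby levels. The lower bound adapts the local averaging argument that Steinerberger used for zero sets of oscillatory functions.
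\end{abstract}

\maketitle

\section{Introduction}
\subsection{Introduction.}
The Riemann--von Mangoldt formula expresses the number of zeros $\rho=\beta+i\gamma$ of the zeta function with $0<\gamma\le t$ as
\begin{equation}\label{rvm}
N(t)=\frac{\theta(t)}{\pi}+1+S(t),
\end{equation}
where $\theta(t)=\arg\Gamma(\frac14+\frac{it}2)-\frac t2\log\pi$ satisfies $\theta'(t)=\frac12\log\frac{t}{2\pi}+O(1/t)$. We take \eqref{rvm} as the definition of $S$, which makes it right-continuous, and extend $S$ to an odd function. Away from the ordinates, $S(t)=\pi^{-1}\arg\zeta(1/2+it)$. Its graph is a sawtooth that descends steadily and jumps up at each zero. A sign change of $S$ is a point where a surplus of zeros turns into a deficit, or conversely. How often does this happen?

In 1946 Selberg \cite{sel1} found $\gtrsim T(\log T)^{1/3}e^{-C\sqrt{\log\log T}}$ sign changes in $[T,2T]$. Ghosh \cite{ghosh} raised this to $T(\log T)^{1-o(1)}$, and the survey \cite{kk} describes work on shorter intervals. The best unconditional bounds known to us for the number $M(T)$ of these sign changes are due to Selberg and Tsang \cite{sel2,tsang1}:
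$$ T\log T\; e^{-C(\log\log\log T)^2}\lesssim M(T)\lesssim T\log T\,\frac{\log\log\log T}{\sqrt{\log\log T}}.$$
Selberg also proved that $S$ is asymptotically Gaussian with standard deviation
$$\sigma=\frac1\pi\sqrt{\tfrac12\log\log T}.$$
Multiplying the Gaussian density at the origin by the speed of descent, and counting one upward crossing for each downward one, leads to his conjecture
\begin{equation}\label{conj}
M(T)=(1+o(1))\frac{T\log T}{\sqrt{\pi\log\log T}}.
\end{equation}
We show that both the lower and the upper bound hold with this order of magnitude.

\subsection{The Main Result.}
Let $M(T,H;a)$ be the largest $r$ for which there are points $t_0<\dots<t_r$ in $[T,T+H]$ at which $S-a$ is alternately positive and negative. Thus $M(T)=M(T,T;0)$. The Riemann Hypothesis is not assumed anywhere.

\begin{theorem}[Main result]
Let $\eta,\kappa>0$ and let $T$ be large in terms of $\eta,\kappa$. If $T^{1/2+\eta}\le H\le T$ and $|a|\le\kappa\sigma$, then
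$$ M(T,H;a)\asymp_{\eta,\kappa}\frac{H\log T}{\sqrt{\log\log T}}.$$
The same bounds hold for the number of $t\in[T,T+H]$ with $S(t)=a$.
\end{theorem}

\noindent\textit{Comments.} We discuss the method, its sources and one consequence.\\

\textbf{1.} Steinerberger \cite{stein} showed that a function which is almost orthogonal to all low frequencies has a large zero set. Local averaging by the heat kernel makes such a function small. Hence boxes that carry $L^1$-mass must have both signs nearby, and it remains to count boxes. The function $S$ is far from oscillatory in this sense, since its low frequencies carry almost all of its variance. We therefore run the argument only on the rare boxes where the low-frequency part happens to be close to $a$ (see Fig.~1). The $L^1$-mass is supplied by the fact that $N(t)$ is an integer. We replace the heat kernel by a positive kernel with compact spectrum, which is better suited to zeros off the critical line.

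\begin{figure}[h!]
\centering
\begin{tikzpicture}[xscale=1.1,yscale=0.85]
\draw (0,0) -- (9,0);
\node at (9.25,0) {$a$};
\draw [thick] (0,2.1) -- (0.8,1.1) -- (0.8,2.1) -- (1.9,0.725) -- (1.9,1.725) -- (3.1,0.225) -- (3.1,1.225) -- (4.4,-0.4) -- (4.4,0.6) -- (5.3,-0.525) -- (5.3,0.475) -- (6.5,-1.025) -- (6.5,-0.025) -- (7.6,-1.4) -- (7.6,-0.4) -- (8.5,-1.525) -- (8.5,-0.525) -- (9,-1.15);
\draw [thick,dashed] plot [smooth] coordinates {(0,1.7) (2,1.2) (4.8,0) (7,-0.7) (9,-1.05)};
\draw [ultra thick] (3.8,-0.9) rectangle (5.9,0.9);
\end{tikzpicture}
\caption{A sketch of $S$ and its local average. Where the average is close to $a$, the sawtooth has to cross that level.}
\end{figure}

\textbf{2.} The boxes just described make up a proportion of only about $1/\sigma$, so they could all lie in the exceptional sets of the usual estimates. The main work is to prove those estimates, including a zero density estimate, conditionally on the value of the low-frequency part and with no loss. Several devices are borrowed. Comparing $\int|S|$ with $|\int S|$ on short intervals is already the basis of Selberg's work \cite{sel1}, and the mollifier argument is modelled on his. Truncating exponentials separately on blocks of primes comes from Harper \cite{harper} and Radziwi\l\l{} \& Soundararajan \cite{rs}. Majorizing a constraint on a prime sum by a Dirichlet polynomial, inside a mollified moment, is done by Arguin, Bourgade \& Radziwi\l\l{} \cite{abr} and Arguin \& Bailey \cite{ab} for large values of $|\zeta|$. Dobner \cite{dobner} controls zeros under a tilted measure to produce large values of $S$.\\

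\textbf{3.} Define the Gram points $g_n>7$ by $\theta(g_n)=n\pi$, $n\ge-1$, and list the positive ordinates with multiplicity as $\gamma_1\le\gamma_2\le\dots$. In its original form, Gram's law places $\gamma_n$ in $(g_{n-2},g_{n-1}]$. It is known to fail for almost all $n$ (see Korolev \cite{kor}). Theorem 1 tells us how often it is correct.

\begin{corollary} As $N\to\infty$,
$$\#\left\{n\le N: g_{n-2}<\gamma_n\le g_{n-1}\right\}\asymp\frac{N}{\sqrt{\log\log N}}.$$
\end{corollary}

\subsection{A refinement for averages over the level.}
We do not prove the asymptotic formula \eqref{conj} at the single level $a=0$. We do obtain its constant after averaging over a range of levels, which may grow arbitrarily slowly. Let $\Phi$ denote the standard normal distribution function.

\begin{theorem}
Let $\eta>0$, let $T$ be large and let $T^{1/2+\eta}\le H\le T$. Uniformly in $a\in\mathbb R$,
\begin{equation}\label{be}
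\frac1H\left|\left\{t\in[T,T+H]:S(t)\le a\right\}\right|=\Phi\left(\frac a\sigma\right)+O_\eta\left(\frac1{\sqrt{\log\log T}}\right).
\end{equation}
Moreover, for $1\le\Delta\le\sigma$,
$$\frac1{2\Delta}\int_{-\Delta}^{\Delta}M(T,H;a)\,da=\frac{H\log T}{\sqrt{\pi\log\log T}}\left(1+O_\eta\left(\frac1\Delta+\frac{\Delta^2}{\sigma^2}\right)\right).$$
\end{theorem}

The error term of Selberg and Tsang \cite{sel2,tsang1} in \eqref{be} is larger by a factor $\log\log\log T$.

\section{Proofs}
\subsection{Proof of Theorem 1}
There are four preliminary steps. Lemma 1 says that a local average of $S$ equals a sum $P$ over primes, up to a contribution from zeros off the critical line. Lemma 2 estimates mean values on the set where $P$ lies in a given interval of bounded length. Lemma 3 shows that such sets have the expected size, and Lemma 4 shows that zeros off the line do not accumulate on them. After that, the lower bound follows from local cancellation and the upper bound from the monotonicity of $N(t)$.\\

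We may assume $\eta\le1/8$. By subdividing the interval, it suffices to treat
$$I=[T,T+H],\qquad \tfrac12T^{1/2+\eta}\le H\le 2T^{1/2+\eta}.$$
Put $L=\log T$ and $\lambda=L/K$. Here $K\ge40/\eta$ is a large constant, and $T$ is always large in terms of $K$ and all other fixed data. Fix an even function $k\ge0$ with $\int k=1$ whose Fourier transform $\widehat k(\xi)=\int k(v)e^{-iv\xi}dv$ belongs to $C_c^\infty(-1,1)$. The constants $C$, and those implicit in $\lesssim$ and $O(\cdot)$, depend only on $\eta$ and $k$ unless indicated. \emph{In particular they do not depend on $K$.}

We write $\E_I$ and $\PP_I$ for normalized Lebesgue measure on $I$. The symbols $\E$, $\PP$ and $\|\cdot\|_q$ refer to Haar measure on the torus of all $z=(z_p)_{p\le T}$ with $|z_p|=1$, indexed by primes. A function of $z$ is also regarded as a function of $t$, through $z_p=p^{-it}$. Extend $z_p$ completely multiplicatively to $z_n$. A \emph{polynomial of length at most $Y$} is a linear combination of the $z_m\overline{z_n}$ with $m,n\le Y$. Lengths are submultiplicative, and for such a polynomial $G$,
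\begin{equation}\label{mv}
|\E_IG-\E G|\le \frac{2Y^2}{H}\|G\|_2,\qquad\quad \E_IG\le4\pi\,\E G\quad\mbox{if $G\ge0$ and $Y\le H$.}
\end{equation}
Indeed, there are at most $Y^2$ frequencies $\log(m/n)$, and the nonzero ones have size at least $1/Y$. This gives the first bound. For the second, majorize the indicator of $I$ by $2(\sin(u/2)/(u/2))^2$ with $u=(t-T)/H$.

We also use Hoeffding's inequality. If $U$ is a sum of independent mean-zero variables bounded by numbers $c_p$, and $s^2=\sum c_p^2$, then
\begin{equation}\label{hoef}
\|U\|_q\lesssim s\sqrt q,\qquad \|e^U\|_q\le e^{qs^2/2}\qquad(q\ge1).
\end{equation}
Finally, Mertens' estimates give, for $B,x\ge2$,
\begin{equation}\label{mert}
\sum_{p\le x}\frac{(\log p)^2}{p}\lesssim(\log x)^2,\qquad \sum_{p\le x}\frac1p\min\left(1,\frac{B\log p}{\log x}\right)^2\lesssim\log B.
\end{equation}

\medskip
\noindent\textit{Local averages.} For a bounded function $q$ on $[0,\infty)$ that vanishes beyond $\lambda$, set
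$$P[q]=\frac1\pi\Im\sum_p\sum_{m\le10}\frac{q(m\log p)\,z_p^m}{m\,p^{m/2}},\qquad\mbox{and let}\qquad P=P\big[\widehat k(\cdot/\lambda)\big].$$
The kernels $k_\pm(v)=\pm v\,k(v\mp1)$ also have integral $1$ and Fourier transform in $C_c^\infty(-1,1)$. Zeros off the line are measured by
$$Y_\nu(t)=\sum_{\beta>1/2}\frac{\cosh\left(2\nu(\beta-\frac12)\right)-1}{1+\nu^2(\gamma-t)^2}.$$

\begin{lemma}
For $T/2\le t\le3T$ and $1\le\nu\le\lambda$,
\begin{gather}
\left|\int S(t+v/\lambda)k(v)\,dv-P(t)\right|\le\frac1{100}+CY_\lambda(t),\label{avg}\\
\pm\left(S(t)-P\big[\widehat{k_\pm}(\cdot/\nu)\big](t)\right)\le C\left(Y_\nu(t)+\frac L\nu\right).\label{sand}
\end{gather}
\end{lemma}

\begin{proof}
We use the convolution formula of Selberg and Tsang \cite[Lemma 5]{tsang2}, which is obtained by moving the contour to $\Re s=2$ around horizontal cuts. If $\widehat V\in C_c^\infty(\mathbb R)$, then
\begin{align*}
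\int\log\zeta(\tfrac12+it+iu)V(u)\,du&=\sum_{n\ge2}\frac{\Lambda(n)\widehat V(\log n)}{n^{1/2+it}\log n}+2\pi\sum_{\beta>1/2}\int_0^{\beta-1/2}V(\gamma-t-i\alpha)\,d\alpha\\
&\qquad-2\pi\int_0^{1/2}V(-t-i\alpha)\,d\alpha.
\end{align*}
Let $V(u)=\nu h(\nu u)$ with $h\in\{k,k_+,k_-\}$, and take imaginary parts. The function $h$ is real on $\mathbb R$, and $|h(v+iw)|+|h'(v+iw)|\lesssim e^{|w|}/(1+v^2)$. Hence
$$|\Im V(\gamma-t-i\alpha)|\lesssim\frac{\nu^2\alpha e^{\nu\alpha}}{1+\nu^2(\gamma-t)^2}.$$
Since $v^2e^v\lesssim\cosh2v-1$, the zeros contribute $O(Y_\nu(t))$. The last integral is $O(1/T)$. The prime powers $p^m$ with $m>10$ contribute at most $\frac1{100}\int|h|$. Dividing by $\pi$ proves \eqref{avg}, and also gives
$$\int S(t+v/\nu)k_\pm(v)\,dv=P\big[\widehat{k_\pm}(\cdot/\nu)\big](t)+O(1+Y_\nu(t)).$$
By \eqref{rvm}, $S(u)+Lu$ is increasing on $[T/4,4T]$. As $\pm k_\pm(v)$ has the sign of $v$,
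$$\pm\big(S(t+v/\nu)-S(t)\big)k_\pm(v)\ge-\frac L\nu|vk_\pm(v)|\qquad\mbox{for }|v|\le T/4.$$
The range $|v|>T/4$ is negligible, because $|S(u)|\lesssim\log(2+|u|)$. Integrating in $v$ gives \eqref{sand}.
\end{proof}

\noindent\textit{Conditioning on the value of $P$.} Let $J=\lceil10\log\sigma\rceil$, $x_j=\exp(\lambda e^{-j})$ and $y=x_J$, so that $\log y\le\lambda\sigma^{-10}$. Split
$$P=P_0+P_1+\dots+P_J,$$
where $P_0$ collects the primes $p\le y$ and, for $j\ge1$, $P_j$ collects those in $(x_j,x_{j-1}]$. Under $\E$ these blocks are independent. We write $\E_0$ for integration in the variables $z_p$ with $p\le y$ only. Set
$$\ell_0=2\lceil\sigma^4\rceil,\qquad\ell_j=2j\lceil\sqrt K\rceil\quad(j\ge1),\qquad E_j(\xi)=\sum_{n<\ell_j}\frac{(i\xi P_j)^n}{n!}.$$

We record three facts. First, a polynomial of degree at most $3\ell_j$ in each $P_j$ has length at most $T^{\eta/10}$ once $K$ is large, since the logarithm of its length is at most
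$$30\Big(\ell_0\log y+\sum_{j\ge1}\ell_j\lambda e^{1-j}\Big)\lesssim \frac{L}{\sqrt K}.$$
We call such polynomials \emph{short}.

Second, \eqref{hoef} gives $\|P_0\|_q\lesssim\sigma\sqrt q$ and $\|P_j\|_q\lesssim\sqrt q$ for $j\ge1$. Thus, for any fixed $A\ge1$ and $K$ large in terms of $A$,
\begin{equation}\label{mom}
\left\|(AP_j/\ell_j)^{\ell_j}\right\|_4\le\big(CA\ell_j^{-1/4}\big)^{\ell_j}\le e^{-\ell_j}\qquad(0\le j\le J).
\end{equation}

Third, the term of $P$ belonging to $p$ has mean zero, size $O(p^{-1/2})$ and variance
$$s_p^2=\frac{\widehat k(\log p/\lambda)^2}{2\pi^2p}+O(p^{-2}).$$
In particular $\E P^2=\sigma^2+O_K(1)$. If $|\xi|\le A$ and $p\ge CA^2$, Taylor's formula bounds the characteristic function of this term by $\exp(-\xi^2s_p^2/3)$. The sum of $s_p^2$ over $CA^2\le p\le y$ is $(1+o(1))\sigma^2$. Hence, for any fixed $A$,
\begin{equation}\label{char}
|\E e^{i\xi P}|\le|\E e^{i\xi P_0}|\le e^{-\sigma^2\xi^2/4}\qquad(|\xi|\le A).
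\end{equation}

Let $\one_b$ denote the indicator of the set $\{|P-b|\le1\}$.

\begin{lemma}
Let $G\ge0$ be a polynomial of length at most $T^{1/2+\eta/2}$, and let $G'\in L^2$ depend only on the $z_p$ with $p>y$. Then, uniformly in $b\in\mathbb R$,
$$\E_I[\one_bG]+\E[\one_bG]\lesssim\frac{\|G'\|_2}{\sigma}+\|G-G'\|_2.$$
In particular $\E_I\one_b+\E\one_b\lesssim1/\sigma$.
\end{lemma}

\begin{proof}
We construct a short polynomial $W\ge\one_b$ with
\begin{equation}\label{W}
\|W\|_2\lesssim1,\qquad\|\E_0W\|_2\lesssim1/\sigma.
\end{equation}
This suffices, since \eqref{mv} bounds the left-hand side of the lemma by a constant times
$$\E[WG]=\E[(\E_0W)G']+\E[W(G-G')].$$

For $0\le j\le J$ let $r_j=(10P_j/\ell_j)^{\ell_j}$ and $V_j=P_1+\dots+P_j$, with $V_0=0$. Define
$$\Pi_j(\xi)=\prod_{j<n\le J}E_n(\xi),\qquad D_{j,c}=\int_0^{1/2}e^{-i\xi c}E_0(\xi)\Pi_j(\xi)\,d\xi,$$
and
$$W=r_0+36|D_{0,b}|^2+216\sum_{j=1}^Jr_j(1+V_j^2)\sum_{m\in\mathbb Z}\frac{|D_{j,b+m}|^2}{1+m^2}.$$
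This is a short polynomial, and all its summands are nonnegative. Taylor's formula gives
\begin{equation}\label{tay}
|E_j(\xi)-e^{i\xi P_j}|\le\frac{|\xi P_j|^{\ell_j}}{\ell_j!}\le7^{-\ell_j}r_j\qquad(0\le\xi\le1/2).
\end{equation}

Suppose that $|P-b|\le1$. If $r_0>1$, then $W\ge1$. Otherwise let $j\ge1$ be the largest index with $r_j>1$, and put $j=0$ if there is none. By \eqref{tay},
$$\left|E_0(\xi)\Pi_j(\xi)-e^{i\xi(P-V_j)}\right|\le\prod_{n=0}^J(1+7^{-\ell_n})-1\le\frac12.$$
Therefore $|D_{j,c}|\ge\frac12(\cos\frac12-\frac12)\ge\frac16$ whenever $|P-V_j-c|\le1$. If $j=0$, take $c=b$. If $j\ge1$, take $c=b+m$, where $m$ is an integer nearest to $P-V_j-b$. Then $|m|\le|V_j|+3/2$, so that $1+m^2\le6(1+V_j^2)$. In both cases $W\ge1$.

It remains to prove \eqref{W}. By \eqref{mom}, \eqref{tay} and independence, $\|\Pi_j(\xi)\|_4\lesssim1$ for $0\le\xi\le1/2$, and $\|D_{j,c}\|_4\lesssim1$. Let $\widetilde D_{j,c}$ be $D_{j,c}$ with $E_0(\xi)$ replaced by $e^{i\xi P_0}$. Then $\|D_{j,c}-\widetilde D_{j,c}\|_4\lesssim e^{-\ell_0}$, and \eqref{char} gives
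$$\E_0|\widetilde D_{j,c}|^2\le\int_0^{1/2}\!\!\int_0^{1/2}e^{-\sigma^2(\xi-\xi')^2/4}|\Pi_j(\xi)||\Pi_j(\xi')|\,d\xi\,d\xi'\lesssim\frac1\sigma\int_0^{1/2}|\Pi_j(\xi)|^2d\xi.$$
Consequently $\big\|\E_0|D_{j,c}|^2\big\|_2\lesssim1/\sigma$. For $j\ge1$, the factor $r_j(1+V_j^2)$ depends only on the blocks $1,\dots,j$, none of which occurs in $D_{j,c}$. Its $L^2$-norm is $O(je^{-\ell_j})$ by \eqref{hoef} and \eqref{mom}. Summing over $j$ and $m$, and using $\|r_0\|_2\le e^{-\ell_0}$, proves \eqref{W}.
\end{proof}

Here is a first application. Suppose that $q$ vanishes beyond $\lambda$ and $|q(u)|\lesssim\min(1,Bu/\lambda)$ for some $B\ge2$. By \eqref{hoef} and \eqref{mert}, both $P[q]$ and its part with $p>y$ have $L^4$-norm $O(\sqrt{\log B})$. Their difference has $L^4$-norm $O(B\log y/\lambda)=O(B\sigma^{-10})$. Lemma 2, applied to their squares, yields
\begin{equation}\label{Q}
\E_I\left[\one_bP[q]^2\right]\lesssim\left(\frac1\sigma+\frac B{\sigma^{10}}\right)\log B.
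\end{equation}

\begin{lemma}
Let $w$ be a fixed bounded function with $w'(v)=\int\omega(\xi)e^{i\xi v}d\xi$, where $\omega\in C_c^\infty(\mathbb R)$. If $K$ is large in terms of $w$, then, uniformly in $a\in\mathbb R$,
$$|\E_Iw(P-a)-\E w(P-a)|\lesssim_w e^{-\sqrt K}/\sigma.$$
\end{lemma}

\begin{proof}
Let $\omega$ be supported in $[-A,A]$ with $A\ge1$, and consider the short polynomial
$$D=w(-a)+\int\omega(\xi)e^{-i\xi a}\,\frac{E_0(\xi)\cdots E_J(\xi)-1}{i\xi}\,d\xi.$$
Put $\varepsilon_j(\xi)=e^{-i\xi P_j}E_j(\xi)-1$ and $\Psi=\prod_{j=0}^J(1+\varepsilon_j)-1$. Then $\Psi(0)=0$ and
\begin{equation}\label{diff}
D-w(P-a)=\int\omega(\xi)e^{i\xi(P-a)}\frac{\Psi(\xi)}{i\xi}\,d\xi.
\end{equation}
Give $C^3[-A,A]$ the submultiplicative norm $\sum_{n\le3}\sup|f^{(n)}|/n!$. From $\varepsilon_j(0)=0$ and
$$\varepsilon_j'(\xi)=-iP_je^{-i\xi P_j}\frac{(i\xi P_j)^{\ell_j-1}}{(\ell_j-1)!}$$
we see that the norm of $\varepsilon_j$ is at most
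$$C\ell_j^3(1+P_j^2)\frac{(AP_j)^{\ell_j}}{\ell_j!}\le R_j:=(1+P_j^2)\left(\frac{4AP_j}{\ell_j}\right)^{\ell_j}.$$
So the norm of $\Psi$ is at most the short polynomial $R=\prod_{j\ge0}(1+R_j)-1$, and the $C^2$-norm of $\Psi(\xi)/\xi$ is $O(R)$. Two integrations by parts in \eqref{diff} give
$$|D-w(P-a)|\lesssim_w\frac{R}{1+(P-a)^2}\lesssim\sum_{m\in\mathbb Z}\frac{\one_{a+m}R}{1+m^2}.$$

Let $R'=\prod_{j\ge1}(1+R_j)-1$. By \eqref{mom}, $\|R_j\|_2\lesssim\ell_j^{1/2}e^{-\ell_j}$. Expanding the products and using independence, we get $\|R'\|_2\lesssim e^{-\sqrt K}$ and $\|R-R'\|_2\lesssim e^{-\ell_0/2}$. By Lemma 2, the mean of $|D-w(P-a)|$ is $O_w(e^{-\sqrt K}/\sigma)$ under both $\E_I$ and $\E$. Finally $\|D\|_2\lesssim_w1$, so \eqref{mv} gives $|\E_ID-\E D|\lesssim_wT^{-1/2}$.
\end{proof}

\noindent\textit{Zeros off the line.} The next lemma is the conditional zero density estimate.

\begin{lemma}
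Uniformly in $b\in\mathbb R$ and $1\le\nu\le\lambda$,
$$\E_I[\one_bY_\nu]\lesssim\frac{\nu}{L\sigma}.$$
\end{lemma}

\begin{proof}
Let $X=T^{\eta/20}$, so that $e^{2\nu}\le X$. Fix a smooth $g$ with $0\le g\le1$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and put
$$\mathcal M(s)=\sum_n\frac{\mu(n)}{n^s}\,g\left(\frac{\log n}{\log X}\right),\qquad f=\zeta\mathcal M-1,\qquad \varphi(\tau)=|f(\tfrac12+i\tau)|^2.$$
The Dirichlet coefficients of $f$ vanish for $n\le X$ and are bounded by the divisor function. On the critical line $|\mathcal M|\lesssim X$, and hence $\varphi(\tau)\lesssim X^2(1+|\tau|)^{1/2}$.

\smallskip
\textit{Step 1: the critical line.} We claim that
\begin{equation}\label{crit}
\E_I\left[\one_b(t)\varphi(t+h)\right]\lesssim1/\sigma\qquad(|h|\le H).
\end{equation}
The approximate functional equation \cite[Theorem 4.15]{tit} states that, for $N_1,N_2\ge1$ with $2\pi N_1N_2=\tau$,
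$$\zeta(\tfrac12+i\tau)=\sum_{n\le N_1}n^{-1/2-i\tau}+\chi\sum_{n\le N_2}n^{-1/2+i\tau}+O\big(N_1^{-1/2}+N_2^{-1/2}\big),$$
where $\chi=e^{-2i\theta(\tau)}$. Let $|\tau-T|\le2H$ and $N_0=\sqrt{T/2\pi}$, and take $N_1=N_0X^u$ with $|u|\le1$. Replacing $N_2$ by $N_0X^{-u}$ leaves a total error $O(X^{1/2}T^{\eta-1/4})=O(1/X)$. Averaging over $u$ against a fixed smooth even probability density supported in $[-1,1]$ gives
$$\varphi(\tau)\lesssim1+|\mathcal A\mathcal M|^2(\tfrac12+i\tau),\qquad\mathcal A(s)=\sum_n\frac{g_1(\log n/L)}{n^s}.$$
Here only $n\le N_0X$ occur, and each derivative of $g_1$ is bounded independently of $T$. Write the cutoff in $\mathcal M$ as $g_2(\log n/L)$.

At $\tau=t+h$, the function $G=|\mathcal A\mathcal M|^2$ is a polynomial of length at most $N_0X^3\le T^{1/2+\eta/2}$. The shift $h$ only rotates each $z_p$, so we may ignore it when computing the norms in Lemma 2. Extend $g_1,g_2$ smoothly to functions supported in $[-1,1]$, and write $g_j(r)=\int\psi_j(v)e^{-ivr}dv$. The $\psi_j$ decay faster than any power, uniformly in $T$. On the torus,
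$$\mathcal A\mathcal M=\iint\psi_1(v)\psi_2(v')\prod_{p\le T}\frac{1-z_pp^{-1/2-iv'/L}}{1-z_pp^{-1/2-iv/L}}\,dv\,dv'.$$
Write the product as $e^{U}e^{U'}$, where $U$ and $U'$ are the sums of the logarithms of the factors with $p\le y$ and $p>y$ respectively. These logarithms are independent and have mean zero. With $B=2+|v-v'|$, they are $O(p^{-1/2}\min(1,B\log p/L))$. By \eqref{hoef} and \eqref{mert},
$$\|e^U\|_8+\|e^{U'}\|_8\lesssim B^C,\qquad\|U\|_8\lesssim B\sigma^{-10}.$$
Since $|e^U-1|\le|U|(1+|e^U|)$, the function $\mathcal B=\iint\psi_1(v)\psi_2(v')e^{U'}dv\,dv'$ satisfies $\|\mathcal B\|_4\lesssim1$ and $\|\mathcal A\mathcal M-\mathcal B\|_4\lesssim\sigma^{-10}$. It depends only on the primes $p>y$. Lemma 2 with $G'=|\mathcal B|^2$ proves \eqref{crit}.

Let $\mathsf p_r(h)=r/(\pi(r^2+h^2))$ be the Poisson kernel. For $t\in I$, the range $|h|>H$ contributes $O(rX^2T^{1/2}/H)=O(r/\sigma)$ to $\mathsf p_r*\varphi(t)$. Hence
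\begin{equation}\label{pois}
\E_I\left[\one_b\cdot(\mathsf p_r*\varphi)\right]\lesssim(1+r)/\sigma\qquad(r>0).
\end{equation}

\smallskip
\textit{Step 2: the half-plane.} Write $s=\frac12+\alpha+i\tau$. The function
$$F(s)=f(s)X^{s-1/2}\,\frac{s-1}{s}$$
is holomorphic for $\alpha\ge0$, where it is $O_T((1+|\tau|)^{1/3})$. It is therefore the Poisson integral of its boundary values: apply the Poisson formula to the bounded function $F(s)/(1+\epsilon s)$ and let $\epsilon\to0$. By Cauchy--Schwarz,
\begin{equation}\label{half}
|f(s)|^2\le4X^{-2\alpha}\,\mathsf p_\alpha*\varphi(\tau)\qquad(\alpha>0,\ |s-1|\ge1).
\end{equation}

\smallskip
\textit{Step 3: counting zeros.} Fix $t\in I$, and define
$$\Omega(s)=\frac{\cosh(2\nu\alpha)-1}{1+\nu^2(\tau-t)^2}\quad(\alpha\ge0),\qquad\Omega(s)=0\quad(\alpha<0).$$
This function is locally $C^{1,1}$. The second derivative of $1/(1+v^2)$ is at most $2/(1+v^2)$ in absolute value. For $\alpha>0$ the Laplacian of $\Omega$ therefore satisfies
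$$0\le\nabla^2\Omega\le6\pi\nu\, e^{2\nu\alpha}\,\mathsf p_{1/\nu}(\tau-t).$$
The function $1-f^2=\zeta\mathcal M(2-\zeta\mathcal M)$ vanishes at each zero of $\zeta$ to at least the same order. Its only possible pole is at $s=1$, of order at most $2$. Green's formula gives
\begin{equation}\label{green}
2\pi Y_\nu(t)\le4\pi\Omega(1)+\iint_{\alpha>0}\log|1-f^2|\;\nabla^2\Omega\;d\alpha\,d\tau.
\end{equation}
There is no contribution from infinity, because $e^{2\nu\alpha}(1+\tau^2)^{-1}\log|1-f^2|$ is integrable over $\alpha>0$. Indeed, for $\Re s\ge2$ we have $|f|\le1/2$ and $|f|\lesssim_TX^{-\alpha}$. On the disc of radius $2$ about $2+i\tau$, with $|\tau|\ge3$, the sub-mean value inequality bounds the $L^1$-norm of $\log|1-f^2|$ by $O_T(\log|\tau|)$.

Since $\nabla^2\Omega\ge0$, we may replace $\log|1-f^2|$ in \eqref{green} by $\log(1+|f|^2)$. The term $\Omega(1)$ and the disc $|s-1|\le1$ then contribute $O(Le^{3\nu}/T^2)=O(1/T)$. Elsewhere we use $\log(1+|f|^2)\le|f|^2$, the bound \eqref{half}, and $\mathsf p_{1/\nu}*\mathsf p_\alpha=\mathsf p_{\alpha+1/\nu}$. The result is
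$$Y_\nu(t)\lesssim\frac1T+\nu\int_0^\infty X^{-\alpha}\,\mathsf p_{\alpha+1/\nu}*\varphi(t)\,d\alpha.$$
Multiply by $\one_b$, average over $I$ and apply \eqref{pois}. Since $\log X=\eta L/20$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem 1.]
Let $Z$ be the number of $t\in I$ with $S(t)=a$. All jumps of $S$ in $I$ are upward, so $S$ takes the value $a$ between any point where $S>a$ and any later point where $S<a$. Hence $M(T,H;a)\le2Z+1$, and it suffices to bound $M(T,H;a)$ from below and $Z$ from above.

\smallskip
\textit{The lower bound.} Let $\mathcal E=\{t\in I:|P(t)-a|\le1/100\}$. Take
$$w(v)=\epsilon(10^{-4}-v^2)k(Av),$$
with $A$ so large that $\int w>0$ and $\epsilon>0$ so small that $w\le1$. Then $w$ minorizes the indicator of $[-1/100,1/100]$, and $\widehat w\in C_c^\infty$. Under $\E$, the variable $P/\sigma$ tends in law to a standard Gaussian, by Lyapunov's central limit theorem. Fourier inversion, \eqref{char} and dominated convergence give, uniformly in $a$,
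$$\sigma\,\E w(P-a)=\frac1{2\pi}\int\widehat w(\xi/\sigma)e^{-i\xi a/\sigma}\,\E e^{i\xi P/\sigma}d\xi=\frac{e^{-a^2/2\sigma^2}}{\sqrt{2\pi}}\int w+o(1).$$
By Lemma 3 there is $c_0>0$, depending on $\kappa$ but not on $K$, such that
$$\PP_I(\mathcal E)\ge c_0/\sigma$$
for all large $K$. By Lemma 4 and Markov's inequality, the part of $\mathcal E$ on which the term $CY_\lambda$ in \eqref{avg} exceeds $1/100$ has probability $O(1/(K\sigma))$. We now fix $K$ so large that this is at most $c_0/(4\sigma)$. On the rest of $\mathcal E$, the function $F_t(v)=S(t+v/\lambda)-a$ has a small average:
\begin{equation}\label{small}
\left|\int F_t(v)k(v)\,dv\right|\le\frac3{100}.
\end{equation}

Next we show that this cancellation is local. For every $v\in\mathbb R$ we claim that
\begin{equation}\label{far}
\E_I\left[\one_a(t)\,|F_t(v)|\right]\lesssim_K(1+v^2)/\sigma.
\end{equation}
For $|v|>L$ this follows from $|F_t(v)|\lesssim|v|$ and Lemma 2. For $|v|\le L$, apply \eqref{sand} at $t+v/\lambda$ with $\nu=\lambda$, and note that $Y_\lambda(t+v/\lambda)\le2(1+v^2)Y_\lambda(t)$. Where $|P-a|\le1$, this gives
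$$|F_t(v)|\lesssim K+(1+v^2)Y_\lambda(t)+|P[q_+](t)|+|P[q_-](t)|,$$
with $q_\pm(u)=e^{-iuv/\lambda}\widehat{k_\pm}(u/\lambda)-\widehat k(u/\lambda)$. Since $q_\pm(0)=0$, the bound \eqref{Q} applies with $B=2+|v|$. Together with Lemmas 2 and 4, it proves \eqref{far}.

As $k$ decays rapidly, \eqref{far} and Markov's inequality provide a constant $B_0=B_0(\eta,\kappa)$ such that $\int_{|v|>B_0}k\le1/100$ and
$$\int_{|v|>B_0}|F_t(v)|k(v)\,dv\le\frac1{100}$$
for all $t\in\mathcal E$ outside a set of probability $c_0/(4\sigma)$. Combining this with \eqref{small}, we obtain a set $\mathcal E'\subset I$ of measure at least $c_0H/(2\sigma)$ on which
\begin{equation}\label{cancel}
\left|\int_{-B_0}^{B_0}F_t(v)k(v)\,dv\right|\le\frac4{100}.
\end{equation}

On the other hand, every box carries $L^1$-mass. Since $N(t+v/\lambda)$ is an integer, \eqref{rvm} shows that, uniformly for $t\in I$ and $|v|\le B_0$,
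$$|F_t(v)|\ge\dist\left(\frac{\theta(t+v/\lambda)}\pi+a,\mathbb Z\right)=\dist\left(\frac{\theta(t)}\pi+a+\frac{Kv}{2\pi},\mathbb Z\right)+o(1).$$
The last distance is a periodic function of $v$, with mean $1/4$ and frequencies in $K\mathbb Z$. Its integral against $k$ is exactly $1/4$, because $\widehat k$ is supported in $(-1,1)$. Therefore
$$\int_{-B_0}^{B_0}|F_t(v)|k(v)\,dv\ge\frac15.$$
Comparing with \eqref{cancel}, we see that $S-a$ takes both signs in $[t-B_0/\lambda,t+B_0/\lambda]$ for every $t\in\mathcal E'$. A maximal $3B_0/\lambda$-separated subset of $\mathcal E'$ has at least $|\mathcal E'|\lambda/(6B_0)$ points. The corresponding boxes are disjoint, and all but at most two lie in $I$. Hence
$$M(T,H;a)\gtrsim_{\eta,\kappa}HL/\sigma.$$

\smallskip
\textit{The upper bound.} Let $K$ be any sufficiently large constant. We first show that, for some constant $C_1\ge1$ and uniformly in $b$,
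\begin{equation}\label{tail}
\PP_I\big(|P-b|\le1,\ |S-P|\ge n\big)\lesssim\frac{\log n}{n^2\sigma}\qquad(C_1K\le n\le\sigma^2).
\end{equation}
Use \eqref{sand} with $\nu=C_1L/n$, where $C_1$ is chosen so that the term $CL/\nu$ is at most $n/2$. With $q_\pm(u)=\widehat{k_\pm}(u/\nu)-\widehat k(u/\lambda)$, we get
$$|S-P|\le\frac n2+CY_\nu+|P[q_+]|+|P[q_-]|.$$
Lemma 4 gives $\E_I[\one_bY_\nu]\lesssim1/(n\sigma)$, and \eqref{Q} with $B=n$ gives $\E_I[\one_bP[q_\pm]^2]\lesssim(\log n)/\sigma$. Markov's inequality now yields \eqref{tail}.

We deduce that, for every real $a$,
\begin{equation}\label{key}
\PP_I\big(|S-P|\ge|P-a|-1\big)\lesssim_K1/\sigma.
\end{equation}
By \eqref{mv} we have $\E_IP^2\lesssim\sigma^2$, so the set $\{|P|>\sigma^2\}$ has probability $O(\sigma^{-2})$. Cover its complement by $O(\sigma^2)$ sets $\{|P-a-m|\le1\}$ with $m\in\mathbb Z$. On such a set, the event in \eqref{key} forces $|S-P|\ge|m|-2$. Use Lemma 2 if $|m|<C_1K+2$, and otherwise use \eqref{tail} with $n=\min(|m|-2,\sigma^2)$. Summing over $m$ gives \eqref{key}. In particular,
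$$\PP_I(|S-a|\le1)\lesssim_K1/\sigma.$$

Finally, consider the points $t\in I$ with $\theta(t)/\pi+a\in\mathbb Z$. They include all solutions of $S(t)=a$. Consecutive points are at distance $d(1+O(1/L))$, where $d=2\pi/L$, and $S$ decreases by at most $1$ on any part of a gap between them. Let $Z_+$ and $Z_-$ count the points with $S\ge a$ and $S\le a$ respectively. We have $S\ge a-1$ on the gap following a point of the first kind, and $S\le a+1$ on the gap preceding a point of the second kind. Thus
$$d(Z_++Z_-)\le H\,\PP_I(S\ge a-1)+H\,\PP_I(S\le a+1)+O(H/L).$$
The left-hand side equals $H+dZ+O(H/L)$, and the two probabilities add up to $1+\PP_I(|S-a|\le1)$. Hence $Z\lesssim_K HL/\sigma$.
\end{proof}

\subsection{Proof of Theorem 2}
No new estimate is needed. By \eqref{key} we may replace $S$ by $P$, and by Lemma 3 we may replace $P$ by a sum of independent variables. Each step costs $O(1/\sigma)$.

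\begin{proof}[Proof of Theorem 2]
Replacing $T$ by a point of $[T,2T]$ changes $\sigma$ by $O(1/L)$, so it suffices to prove \eqref{be} for the interval $I$ used above. Let $w(v)=\int_v^\infty k$. Fix $K$ so large that \eqref{key} holds and Lemma 3 applies to $w$. The symmetric difference of $\{S\le a\}$ and $\{P\le a\}$ is contained in the event in \eqref{key}. Moreover, $w$ differs from the indicator of $(-\infty,0]$ by $O(1/(1+v^2))$. Lemmas 2 and 3 therefore show that the five numbers
$$\PP_I(S\le a),\quad\PP_I(P\le a),\quad\E_Iw(P-a),\quad\E w(P-a),\quad\PP(P\le a)$$
agree up to $O(1/\sigma)$. Under $\E$, the variable $P$ is a sum of independent mean-zero terms of total variance $\sigma^2+O(1)$, and the sum of their third absolute moments is bounded. The Berry--Esseen theorem gives $\PP(P\le a)=\Phi(a/\sigma)+O(\sigma^{-2})$, which proves \eqref{be}.

Now let $H$ be arbitrary in the stated range, and let $Z(a)$ count the solutions of $S(t)=a$ in $[T,T+H]$. For all but finitely many $a$, every solution is a strict downward crossing. Downward and upward crossings alternate, so $M(T,H;a)=2Z(a)+O(1)$ for these $a$. Between ordinates, $S'=-\theta'/\pi=-(1+O(1/L))L/2\p$. A change of variables gives
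$$\int_{-\Delta}^{\Delta}Z(a)\,da=\frac L{2\pi}\big(1+O(1/L)\big)\,\big|\{t\in[T,T+H]:|S(t)|\le\Delta\}\big|.$$
By \eqref{be}, the last measure is
$$\frac{2\Delta H}{\sigma\sqrt{2\pi}}\left(1+O\left(\frac1\Delta+\frac{\Delta^2}{\sigma^2}\right)\right).$$
Since $\pi\sigma\sqrt{2\pi}=\sqrt{\pi\log\log T}$, the second assertion follows.
\end{proof}

\subsection{Proof of Corollary 1}

\begin{proof}
The numbers $s_n=S(g_n)=N(g_n)-n-1$ are integers with $s_{n+1}\ge s_n-1$. The condition $g_{n-2}<\gamma_n\le g_{n-1}$ says that $s_{n-2}\le0$ and $s_{n-1}\ge0$. At least one of these two inequalities always holds, so the indicator of the condition is
$$\one_{\{s_{n-2}\le0\}}+\one_{\{s_{n-1}\ge0\}}-1.$$
Its sum over $n\le N$ equals $\#\{n\le N:s_n=0\}+O(1)$. By \eqref{rvm}, every zero of $S$ beyond $g_0$ is a Gram point. Apply Theorem 1 with $a=0$ on dyadic intervals. The sum is then
$$\asymp\frac{g_N\log g_N}{\sqrt{\log\log g_N}}\asymp\frac N{\sqrt{\log\log N}}.\qedhere$$
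\end{proof}

\begin{thebibliography}{99}

\bibitem{ab} L.-P. Arguin and E. Bailey, Large deviation estimates of Selberg's central limit theorem and applications, Int. Math. Res. Not. (2023).

\bibitem{abr} L.-P. Arguin, P. Bourgade and M. Radziwi\l\l, The Fyodorov--Hiary--Keating conjecture. I, arXiv:2007.00988.

\bibitem{dobner} A. Dobner, Large deviations of the argument of the Riemann zeta function, Mathematika 70 (2024).

\bibitem{ghosh} A. Ghosh, On Riemann's zeta function: sign changes of $S(T)$, in: Recent Progress in Analytic Number Theory, Vol. 1, Academic Press, 1981, 25--46.

\bibitem{harper} A. J. Harper, Sharp conditional bounds for moments of the Riemann zeta function, arXiv:1305.4618.

\bibitem{kk} A. A. Karatsuba and M. A. Korolev, Behaviour of the argument of the Riemann zeta function on the critical line, Russian Math. Surveys 61 (2006), 389--482.

\bibitem{kor} M. A. Korolev, Gram's law and Selberg's conjecture on the distribution of zeros of the Riemann zeta function, Izv. Math. 74 (2010), 743--780.

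\bibitem{rs} M. Radziwi\l\l{} and K. Soundararajan, Moments and distribution of central $L$-values of quadratic twists of elliptic curves, Invent. Math. 202 (2015), 1029--1068.

\bibitem{sel1} A. Selberg, Contributions to the theory of the Riemann zeta-function, Arch. Math. Naturvid. 48 (1946), 89--155.

\bibitem{sel2} A. Selberg, Old and new conjectures and results about a class of Dirichlet series, in: Proceedings of the Amalfi Conference on Analytic Number Theory (Maiori, 1989), Univ. Salerno, 1992, 367--385.

\bibitem{stein} S. Steinerberger, Oscillatory functions vanish on a large set, arXiv preprint (2017).

\bibitem{tit} E. C. Titchmarsh, The Theory of the Riemann Zeta-Function, second edition, revised by D. R. Heath-Brown, Oxford University Press, 1986.

\bibitem{tsang1} K.-M. Tsang, The distribution of the values of the Riemann zeta-function, Ph.D. thesis, Princeton University, 1984.

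\bibitem{tsang2} K.-M. Tsang, Some $\Omega$-theorems for the Riemann zeta-function, Acta Arith. 46 (1986), 369--395.

\end{thebibliography}

\end{document}
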